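\documentclass[fleqn]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hspace*{\fill}\rule{2.5mm}{2.5mm}\par\medskip}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\Pfof}[1]{\noindent{\bf Proof of #1:} }
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ex}[theo]{Example}
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{Local Fundamental Groups of Collapsed Ricci Limit Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

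\begin{abstract}
We prove that in a Ricci limit space or an $\RCD(K,N)$ space of essential dimension at least three, the loops in a small punctured ball generate a finite subgroup of the fundamental group of a larger punctured ball. This holds at every point, with no lower bound on volume, and the subgroup is trivial at all but countably many points.
\end{abstract}

\section{Introduction}

A basic problem about Gromov--Hausdorff limits is to decide which topological spaces they can be. For a lower bound on sectional curvature, Perelman gave a local answer. Every point has a neighborhood homeomorphic to the cone over a positively curved Alexandrov space \cite{BBI}. When the limit has dimension at least three, this link has finite fundamental group.

For a lower bound on Ricci curvature much less is known, especially when the manifolds collapse. A limit $X$, and more generally an $\RCD(K,N)$ space, has an \emph{essential dimension} $k$: its tangent cones are $\R^k$ almost everywhere \cite{CN,BS}. If $k\le2$ then $X$ is a $k$-manifold, possibly with boundary, by Kitabeppu--Lakzian \cite{KL} and Bru\`e--Deng \cite{BD}. If $k\ge3$ it may contain no open manifold at all, by Hupp--Naber--Wang \cite{HNW} and Zhou \cite{Zh}.

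The positive results for $k\ge 3$ concern loops. Sormani and Wei \cite{SW1,SW2} proved that every Ricci limit space has a universal cover, and Mondino and Wei \cite{MW} extended this to $\RCD$ spaces. Pan and Wei \cite{PW} in the noncollapsed case, and then Wang \cite{Wa1,Wa2} in general, showed that small loops contract in small balls. These theorems say nothing about a locally contractible space. For instance, they do not exclude the suspension of a torus, where small loops contract only by passing through a pole.

In this paper we ask what happens when the center of the ball is removed. We show that the finiteness seen in Alexandrov spaces survives, although there is no longer a link. By $\dim Z\le d$ we mean that every bounded subset of $Z$ has upper box-counting dimension at most $d$.

\begin{theo}\label{main}
Let $X$ be an $\RCD(K,N)$ space, $N<\infty$, of essential dimension $k\ge3$. For every $x\in X$ and $R>0$ there is $r>0$ such that the homomorphism
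\[
\pi_1\big(B_r(x)\setminus\{x\}\big)\to\pi_1\big(B_R(x)\setminus\{x\}\big)
\]
has finite image. The same holds with $\{x\}$ replaced by any closed set $Z\ni x$ with $\dim Z\le k-3$.
\end{theo}

This includes all limits, collapsed or not, of complete $n$-manifolds with a uniform lower Ricci bound, provided that $k\ge3$. The finite groups can be nontrivial only at very few points.

\begin{theo}\label{count}
Let $X$ be as in Theorem~\ref{main} and let $R>0$. There is a closed discrete set outside of which the image in Theorem~\ref{main}, with $Z=\{x\}$, is trivial for small $r$. Hence at all but countably many points $x$, small loops that miss $x$ bound small discs that miss $x$.
\end{theo}

So for fundamental groups $X$ resembles an orbifold, even where it is nowhere a manifold. The dimension bounds are sharp and the finite groups do occur.

\begin{ex}{\rm
The plane, and $\R^{k-2}\subset\R^k$, show that neither $k\ge 3$ nor $\dim Z\le k-3$ can be relaxed by one. Every finite group $G$ embeds in some $SU(m)$. After scaling, the cone over $SU(m)/G$ is an $\RCD(0,m^2)$ space, and the group at its vertex is $G$.}
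\end{ex}

One consequence is that \emph{the suspension of a torus of dimension at least two is not homeomorphic to any Ricci limit space} (Corollary~\ref{cone}). Another is that an isolated singularity in a three-manifold is an orbifold point (Corollary~\ref{three}). For noncollapsed spaces of dimension three much more is known, by Simon--Topping \cite{ST} and Bru\`e--Pigati--Semola \cite{BPiS}. We know of no earlier restriction on punctured neighborhoods in collapsed spaces with $k\ge3$. Theorem~\ref{main} is also a metric counterpart of the theorems of Xu \cite{Xu} and Braun \cite{Br} on log terminal singularities. It does not decide whether $X$ has a basis of simply connected open sets, and it gives no bound for the order of the groups.

The method of \cite{SW2} is to apply volume comparison on covers of balls. This is not available here, since a geodesic in a cover of a punctured ball may run into the puncture. Tangent cones do not help either, since at a singular point they can have dimension less than $k$. We use harmonic functions instead.

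In Section~\ref{covsect} we show that finiteness follows once the cover has a nonvanishing equivariant Lipschitz map into $\ell^1$ of its deck group (Proposition~\ref{crit}). In Section~\ref{ricsect} we build this map from a Green potential. There are two estimates. The first says that every ball of radius $r$ has measure at most $Cr^{k-\delta}$ (Proposition~\ref{vol}). This is where the collapsed directions are counted. The second says that bounded harmonic functions on an arbitrary cover have bounded gradient up to the puncture (Proposition~\ref{grad}). Section~\ref{appl} contains Theorem~\ref{count} and the applications, including a Myers theorem for complements and a general position theorem. Two lemmas about the density of the measure are proved in the appendix.

Several ingredients are borrowed. The use of harmonic measure on a cover goes back to Lyons and Sullivan \cite{LS}. Gradient bounds across small singular sets appear in the work of Honda \cite{Ho} and of Dai--Wang--Wang--Wei \cite{DWWW} on almost smooth spaces. The computation in Lemma~\ref{drift} follows \cite{BS} and \cite{AHPT}, and is related to the integration by parts formula of \cite{BGHZ}. The induction in Lemma~\ref{dens} is modelled on Kapovitch and Wilking \cite{KW}.

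\section{Covers of Complements of Thin Sets}\label{covsect}

\subsection{$\RCD$ Spaces}

Let $(X,d,\m)$ be an $\RCD(K,N)$ space with full support and essential dimension $k$. We may assume $K\le0$ and $N>2$. A \emph{test function} is a bounded Lipschitz function $g\in W^{1,2}$ with $\Delta g\in W^{1,2}\cap L^\infty$. We write $p_t$ for the heat kernel and $P_t$ for the heat semigroup. We use the following facts.

\begin{itemize}
\item[(A)] For all $x$ and $R$ there is $r$ such that every loop in $B_r(x)$ contracts in $B_R(x)$ \cite{Wa2}. So every connected open subset of $X$ has a simply connected cover, with countable deck group.

\item[(B)] There is a Borel set of full measure on which all tangent cones are $\R^k$ with Lebesgue measure, and on which $\m=\theta\,\mathcal H^k$ with
\[
\theta(y)=\lim_{r\to0}\m(B_r(y))/(\omega_kr^k)\in(0,\infty).
\]
The tangent module has dimension $k$ and is generated by gradients of test functions \cite{MN,BS,AHT,GP}.

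\item[(C)] For $0<t\le2$ and $d=d(x,y)$, with derivatives taken in $y$ \cite{JLZ,AHPT},
\[
p_t(x,y)\ge\frac{e^{-d^2/3t}}{C\,\m(B_{\sqrt t}(x))},\qquad
p_t+\sqrt t\,|\nabla p_t|+t|\Delta p_t|\le\frac{C\,e^{-d^2/5t}}{\m(B_{\sqrt t}(x))}.
\]

\item[(D)] If $f$ is a test function and $\phi\ge0$ is a test function plus a constant, then \cite{Gi}
\[
\int\tfrac12|\nabla f|^2\Delta\phi-\phi\la\nabla f,\nabla\Delta f\ra\,d\m\ge\int\phi\,\big(|\Hess f|^2+K|\nabla f|^2\big)\,d\m .
\]
For $r\le1$ there are cutoff functions $\eta:X\to[0,1]$, equal to $1$ on $B_r(y)$ and supported in $B_{2r}(y)$, with $r|\nabla\eta|+r^2|\Delta\eta|\le C$ \cite{MN}.

\item[(E)] If $u$ is harmonic on $B_{2r}(y)$ and $r\le 1$, then $|\nabla u|\le Cr^{-1}\sup|u|$ on $B_r(y)$ \cite{Ji}. For $\beta>\frac{N-2}{N-1}$ the function $|\nabla u|^\beta$ is in $W^{1,2}_{\rm loc}$, and in the weak sense \cite{GV}
\[
\Delta|\nabla u|^\beta\ge\beta K|\nabla u|^\beta,\qquad
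\Delta|\nabla u|^2\ge2\big|\nabla|\nabla u|\big|^2+2K|\nabla u|^2 .
\]
For maximum principles and removable sets see \cite{BB}.

\item[(F)] Under pointed measured Gromov--Hausdorff convergence the essential dimension is lower semicontinuous \cite{Ki}. Heat kernels converge strongly in $W^{1,2}_{\rm loc}$, and so do convergent sequences of functions with uniformly bounded gradients and Laplacians \cite{AH,AHT}. If the limit is $\R^j$, its coordinates are limits of uniformly Lipschitz harmonic functions. An $\RCD(0,N)$ space carrying $j$ harmonic functions with orthonormal gradients splits as $\R^j\times W$, and these functions are the coordinates of $\R^j$ \cite{ABS,BPaS}.
\end{itemize}

\subsection{Thin Sets}

Let $Z_\eps$ denote the $\eps$-neighborhood of $Z$.

\begin{defn}{\rm
A closed set $Z\subset X$ is \emph{thin} if for every bounded set $B$ and every $\delta>0$ we have $\m(Z_\eps\cap B)=O(\eps^{3-\delta})$ as $\eps\to0$.}
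\end{defn}

\begin{lem}\label{path}
Let $Z^1,Z^2,\dots$ be thin and let $y$ lie in none of them. Then every ball contains a point which is joined to $y$ by a geodesic missing all the $Z^i$.

In particular, if $Z$ is thin, any $y,y'\notin Z$ are joined in $X\setminus Z$ by paths of length arbitrarily close to $d(y,y')$, and $U\setminus Z$ is path connected for every connected open set $U$.
\end{lem}

\Pf By the measure contraction property \cite{Ra}, there is a probability measure on geodesics $\gamma:[0,1]\to X$ from $y$ to the given ball whose marginal at time $t$ is at most $Ct^{-N}\m$. Fix $i$. There is $\tau>0$ such that none of these geodesics meets $Z^i$ before time $2\tau$. One that meets $Z^i$ spends a time at least $c\eps$ in $Z^i_\eps$ during $[\tau,1]$. So the probability of meeting $Z^i$ is at most $C\eps^{-1}\eps^{3-\delta}$ for all small $\eps$, and is therefore zero.

For the second statement, apply this to a small ball about $y'$ that misses $Z$. For the third, subdivide a path in $U$, move the vertices off the null set $Z$, and join them by short paths. \qed

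\subsection{A Criterion for Finiteness}

Let $Z$ be thin, $x\in Z$, and let $\Omega\supset B_R(x)$ be open and connected. Let $\pi:Y\to\Omega\setminus Z$ be the universal cover, with deck group $\Gamma$. The group $\Gamma$ acts on $\ell^1(\Gamma)$ by $(h\nu)_g=\nu_{h^{-1}g}$.

\begin{prop}\label{crit}
Suppose that $\nu:\pi^{-1}(B_R(x)\setminus Z)\to\ell^1(\Gamma)$ is equivariant and $\inf\|\nu\|>0$. Suppose also that $\|\nu(a)-\nu(b)\|\le L\ell$ whenever $a$ and $b$ are the ends of a lift of a path of length $\ell$ in $B_R(x)\setminus Z$. Then for small $r$ the image of $\pi_1(B_r(x)\setminus Z)$ in $\Gamma$ is finite.
\end{prop}

\Pf Choose $y_j\notin Z$ with $d(y_j,x)\le2^{-j}R/100$. By Lemma~\ref{path} they lie in order on a path of finite length in $B_R(x)\setminus Z$. Let $\tilde y_j$ be the corresponding points on one lift of this path. Then $\nu(\tilde y_j)$ converges to some $\nu_\infty\ne0$.

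As $g$ leaves every finite subset of $\Gamma$, we have $\|g\nu_\infty-\nu_\infty\|\to2\|\nu_\infty\|$. Hence the stabilizer of $\nu_\infty$ is finite, and distinct points of the orbit $\Gamma\nu_\infty$ are at least some $\sigma>0$ apart.

Take $r<R/3$ with $2Lr<\sigma/3$. Any $z\in B_r(x)\setminus Z$ is joined to $y_j$, for all large $j$, by a path of length at most $2r$ in $B_R(x)\setminus Z$. So for every lift $\tilde z$ the point $\nu(\tilde z)$ is within $\sigma/3$ of a unique point of the orbit. By continuity this point of the orbit is constant along any lift of a loop in $B_r(x)\setminus Z$. Thus the deck transformations defined by such loops at a given $\tilde z$ all fix one point of the orbit, and they lie in a finite group. \qed

\section{Covers with a Lower Ricci Curvature Bound}\label{ricsect}

\subsection{Volumes of Small Balls}

To apply Proposition~\ref{crit} we must first know that points are thin when $k\ge3$.

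\begin{prop}\label{vol}
For every bounded set $B\subset X$ and every $\delta>0$ there is $C$ such that
\[
\m(B_r(x))\le C\,r^{k-\delta}\qquad\forall\, x\in B,\ r\le1 .
\]
Consequently every closed set $Z$ with $\dim Z\le k-3$ is thin.
\end{prop}

The idea is to follow the heat flow from $x$. Along most trajectories the $k$-dimensional volume element grows like $t^{k/2}$. This forces the Hessian of the velocity potential to be large, and Bochner's inequality turns that into growth of entropy with respect to $\m$.

We need two lemmas, which are proved in the appendix. The first is a form of the identity $\Delta=\tr\Hess+\la\nabla\log\theta,\nabla\,\cdot\,\ra$. Put
\[
L_s(y)=-\log\big((4\pi s)^{k/2}p_s(y,y)\big),
\]
which is locally Lipschitz. We let $s\to0$ along a fixed sequence in $(0,1]$.

\begin{lem}\label{drift}
We have $L_s\to\log\theta$ almost everywhere. For every test function $g$,
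\[
\la\nabla L_s,\nabla g\ra\to\Delta g-\tr\Hess g\quad\text{in }L^2,
\]
and the $L^2$ norm of the left side is at most $C(\|\Hess g\|_2+\|\Delta g\|_2)$.
\end{lem}

\begin{lem}\label{dens}
For every $\eps>0$ there is $c=c(\eps,K,N)>0$ such that, for all $x$ and all $r\le\min\{1,\diam X\}$,
\[
\m\big\{y\in B_r(x):\theta(y)<c\,r^{-k}\m(B_r(x))\big\}\le\eps\,\m(B_r(x)).
\]
\end{lem}

\Pfof{Proposition~\ref{vol}}
It is enough to treat small $r$. Fix $x\in B$, and write $p=p_t(x,\cdot)$ and $f_t=-\log p$. Constants do not depend on $x\in B$ or on $r$.

\medskip\emph{An upper bound for the Hessian.}
Let $H(t)=-\int p\log p\,d\m$ and $I(t)=\int p|\nabla f|^2d\m$. Then $H'=I$. By (C) we have $tI(t)\le C$ and $|H(t)-\log\m(B_{\sqrt t}(x))|\le C$ for $t\le 1$.

For $a>0$ the function $f^a=-\log(1+p/a)$ is a test function, and $\partial_tf^a=\Delta f^a-|\nabla f^a|^2$. Let $I_a=\int(p+a)|\nabla f^a|^2d\m\le I$. Integrating by parts and applying (D) with $\phi=p+a$,
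\begin{align*}
I_a'&=\int-|\nabla f^a|^2\Delta p+2(p+a)\la\nabla f^a,\nabla\Delta f^a\ra\,d\m\\
&\le-2\int(p+a)|\Hess f^a|^2d\m-2KI_a .
\end{align*}
Multiply by $t$, integrate over $[r^2,1]$, and let $a\to0$ using Fatou's lemma. This gives
\begin{equation}\label{upper}
\int_{r^2}^1\!\int2t\,|\Hess f|^2p\,d\m\,dt\le H(1)-H(r^2)+C\le-\log\m(B_r(x))+C .
\end{equation}

\emph{Trajectories.}
The density $p$ solves $\partial_tp+\operatorname{div}(p\nabla f)=0$, and $I$ is bounded on $[r^2,1]$. By the superposition principle \cite{AT} there is a probability measure $\mathbb P$ on curves $\gamma:[r^2,1]\to X$ with marginals $p\,\m$ and the following property. For each locally Lipschitz $\phi$ and $\mathbb P$-almost every $\gamma$, the function $\phi(\gamma_t)$ is absolutely continuous with derivative $\la\nabla\phi,\nabla f_t\ra(\gamma_t)$.

Since $t\mapsto f_t$ is $C^1$ with values in the locally Lipschitz functions, the chain rule gives
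\[
\tfrac d{dt}f_t(\gamma_t)=(\partial_tf+|\nabla f|^2)(\gamma_t)=\Delta f_t(\gamma_t).
\]
Apply Lemma~\ref{drift} to $g=p$ and divide by $-p$. We find that
\[
\la\nabla L_s,\nabla f\ra\to-(\Delta p-\tr\Hess p)/p=\Delta f-\tr\Hess f
\]
in $L^1(p\,d\m\,dt)$ on bounded sets. Each curve is bounded, and $L_s\to\log\theta$ at both ends of almost every curve. So we may take $\phi=L_s$ and pass to the limit along a subsequence. With $\Lambda_t=f_t(\gamma_t)-\log\theta(\gamma_t)$ we obtain, for almost every $\gamma$,
\begin{equation}\label{jac}
\Lambda_1-\Lambda_{r^2}=\int_{r^2}^1\tr\Hess f_t(\gamma_t)\,dt .
\end{equation}

\emph{A lower bound for the Hessian.}
Fix $\eps>0$. Constants may now depend on $\eps$. By (C), the functions $p_1(x,\cdot)$ with $x\in B$ are dominated by one bounded integrable function. As $\theta$ is finite almost everywhere, $\Lambda_1\ge-C$ with probability at least $1-\eps$.

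Next choose $A=A(\eps,K,N)\ge1$ so that $\gamma_{r^2}\in B_{Ar}(x)$ with probability at least $1-\eps/2$. On that ball $p_{r^2}(x,\cdot)$ is comparable to $1/\m(B_r(x))$. By Lemma~\ref{dens} applied to $B_{Ar}(x)$, with probability at least $1-\eps$ we have both
\[
f_{r^2}(\gamma_{r^2})\le\log\m(B_r(x))+C\quad\text{and}\quad\theta(\gamma_{r^2})\ge c\,r^{-k}\m(B_r(x)).
\]
Then $\Lambda_{r^2}\le k\log r+C$.

A symmetric $k\times k$ matrix $S$ satisfies $2t|S|^2\ge2\tr S-k/(2t)$. So by (\ref{jac}), with probability at least $1-2\eps$,
\[
\int_{r^2}^12t\,|\Hess f_t|^2(\gamma_t)\,dt\ge2\big(k\log\tfrac1r-C\big)-k\log\tfrac1r=k\log\tfrac1r-2C .
\]
The left side is nonnegative, and its expectation is the left side of (\ref{upper}). Hence $\m(B_r(x))\le Cr^{(1-2\eps)k}$.

Finally, if $\dim Z\le k-3$, then $Z_\eps\cap B$ is covered by $O(\eps^{3-k-\delta})$ balls of radius $2\eps$. Its measure is therefore $O(\eps^{3-2\delta})$. \qed

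\subsection{The Gradient Estimate on Covers}

A covering of an open subset of $X$ inherits the local metric measure structure, so harmonic functions on it make sense. No curvature condition is known for its completion. We therefore push all estimates down to $X$. For a function $F$ on the cover, let $F^\sharp(y)$ be the supremum of $F$ over the fiber above $y$.

\begin{lem}\label{sup}
Suppose the fibers are countable. Let $F\ge0$ satisfy $\Delta F\ge-\lambda F$ weakly on the cover, with $\lambda\ge0$, and let $F^\sharp$ be locally bounded. Then $F^\sharp\in W^{1,2}_{\rm loc}$ and $\Delta F^\sharp\ge-\lambda F^\sharp$ weakly.
\end{lem}

\Pf Over an evenly covered ball, $F^\sharp$ is the supremum of a sequence of subsolutions. The maximum of finitely many of them is a subsolution. These maxima increase and are locally uniformly bounded, so they are bounded in $W^{1,2}_{\rm loc}$ by Caccioppoli's inequality. The inequality passes to the weak limit. \qed

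\begin{prop}\label{grad}
Let $Z$ be thin, $x\in Z$ and $R\le1$. There is a constant $L$ with the following property. If $u$ is harmonic on a covering of $B_{4R}(x)\setminus Z$ with countable fibers, and $|u|\le1$, then $|\nabla u|\le L$ over $B_R(x)\setminus Z$.
\end{prop}

\Pf Fix $\beta$ with $\frac{N-2}{N-1}<\beta<1$ and put $w=(|\nabla u|^\beta)^\sharp$. The gradient bound in (E), applied on each sheet over an evenly covered ball, shows that $w$ is locally bounded on $B_{4R}(x)\setminus Z$. By (E) and Lemma~\ref{sup},
\begin{equation}\label{sub}
\Delta w\ge\beta Kw\qquad\text{on }B_{4R}(x)\setminus Z .
\end{equation}
The constants below do not depend on $u$ or on the covering.

\medskip\emph{The growth of $w$ near $Z$.}
Let $y\in B_{3R}(x)\setminus Z$ and $\rho=d(y,Z)/4$, so that $\overline{B_\rho(y)}\subset B_{4R}(x)\setminus Z$. Lift to the cover a cutoff $\eta$ from (D) which is $1$ on $B_{\rho/4}(y)$ and is supported in $B_{\rho/2}(y)$. By (E),
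\begin{align*}
\Delta(\eta^2|\nabla u|^2)&\ge2\eta^2\big|\nabla|\nabla u|\big|^2-8\eta|\nabla\eta||\nabla u|\big|\nabla|\nabla u|\big|+(\Delta\eta^2+2K)|\nabla u|^2\\
&\ge-C\rho^{-2}|\nabla u|^2 .
\end{align*}
Since $\Delta u^2=2|\nabla u|^2$, the function $F=\eta^2|\nabla u|^2+C\rho^{-2}u^2$ is subharmonic. By Lemma~\ref{sup}, $F^\sharp$ is subharmonic on $B_\rho(y)$. It is at most $C\rho^{-2}$ outside $B_{\rho/2}(y)$, and hence on all of $B_\rho(y)$ by the maximum principle. Thus
\[
w\le C\,d(\cdot,Z)^{-\beta}\qquad\text{on }B_{3R}(x)\setminus Z .
\]
Summing over dyadic shells about the thin set $Z$, we get for every small $\delta>0$
\begin{equation}\label{mass}
\int_{B_{3R}(x)}w\,d\m\le C,\qquad\int_{B_{3R}(x)\cap Z_\eps}w\,d\m\le C_\delta\,\eps^{3-\beta-\delta}.
\end{equation}

\emph{Crossing $Z$.}
Add up cutoffs from (D) over a maximal $\eps$-separated subset of $Z\cap B_{4R}(x)$, and compose the sum with a fixed smooth function. This gives $\chi_\eps$ with values in $[0,1]$ which vanishes near $Z\cap B_{4R}(x)$, equals $1$ outside $Z_{4\eps}$, and satisfies
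\begin{equation}\label{chi}
\eps|\nabla\chi_\eps|+\eps^2|\Delta\chi_\eps|\le C .
\end{equation}
Let $\phi\ge0$ be Lipschitz, with bounded Laplacian and compact support in $B_{3R}(x)$. By (\ref{sub}), $\int w\Delta(\chi_\eps\phi)\,d\m\ge\beta K\int w\chi_\eps\phi\,d\m$. By (\ref{mass}) and (\ref{chi}), the terms containing derivatives of $\chi_\eps$ are $O(\eps^{1-\beta-\delta})$. They tend to zero because $\beta<1$. Therefore
\begin{equation}\label{weak}
\int w\,\Delta\phi\,d\m\ge\beta K\int w\,\phi\,d\m .
\end{equation}

\emph{The bound on $w$.}
Let $\zeta$ be a cutoff with bounded gradient and Laplacian, equal to $1$ on $B_{2R}(x)$ and compactly supported in $B_{3R}(x)$. Let $\psi\ge0$ be bounded and supported in $B_R(x)$. Set $J(t)=\int w\,\zeta\,P_t\psi\,d\m$. Applying (\ref{weak}) to $\phi=\zeta P_t\psi$, we have for $0<t\le1$
\[
J'(t)\ge\beta KJ(t)-\int w\big(|\Delta\zeta|P_t\psi+2|\nabla\zeta||\nabla P_t\psi|\big)d\m\ge\beta KJ(t)-C\|\psi\|_1 .
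\]
The last step uses (\ref{mass}), (C), and the fact that the derivatives of $\zeta$ vanish within distance $R$ of the support of $\psi$. Also $J(1)\le C\|\psi\|_1$. Integrating from $0$ to $1$ gives $\int w\psi\,d\m\le C\|\psi\|_1$. As $\psi$ is arbitrary, $w\le C$ on $B_R(x)$. \qed

\subsection{Finiteness}

By Proposition~\ref{vol}, Theorem~\ref{main} is a special case of the following.

\begin{theo}\label{thinthm}
Let $Z$ be thin and $x\in Z$. For every neighborhood $U$ of $x$ there is $r>0$ such that $\pi_1(B_r(x)\setminus Z)$ has finite image in $\pi_1(U\setminus Z)$.
\end{theo}

\Pf It suffices to take $U=\Omega=B_{6R}(x)$, with $R\le 1$ so small that $X\ne B_{7R}(x)$. Let $\pi:Y\to\Omega\setminus Z$ be the universal cover and $\Gamma$ its deck group. Choose a small ball $D$ whose closure lies in an evenly covered open subset of $\Omega\setminus(Z\cup\overline{B_{4R}(x)})$. Let $\tilde D$ be one sheet over $D$. Let $G\in W^{1,2}_0(\Omega)$ solve $-\Delta G=1_D$. It is bounded.

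Exhaust $Y$ by increasing relatively compact open sets $Y_j\supset\tilde D$. If $v\in W^{1,2}_0(Y_j)$, then $(\sum_gv^2\circ g)^{1/2}$ descends to a function in $W^{1,2}_0(\Omega)$ with the same $L^2$ norm and no larger energy. So the Poincar\'e inequality of $\Omega$ holds on $W^{1,2}_0(Y_j)$, and there is a solution $v_j\in W^{1,2}_0(Y_j)$ of $-\Delta v_j=1_{\tilde D}$. The $v_j$ are nonnegative and increase with $j$.

Extended by zero, $v_j$ satisfies $-\Delta v_j\le1_{\tilde D}$ on $Y$. The locally finite sum $V_j=\sum_gv_j\circ g$ descends to a function with compact support in $\Omega\setminus Z$, and $-\Delta V_j\le1_D$. Hence $V_j\le G$. It follows that $v=\lim v_j$ is a bounded positive solution of $-\Delta v=1_{\tilde D}$ on $Y$, and that
\[
V=\sum_{g\in\Gamma}v\circ g\le G\circ\pi .
\]
Thus $V$ descends to a bounded positive harmonic function on $B_{4R}(x)\setminus Z$. By (\ref{chi}) and thinness, $Z$ has zero capacity there. So $V$ extends harmonically to $B_{4R}(x)$, and by Harnack's inequality it is bounded below on $B_R(x)$ by a positive constant.

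Define $\nu(a)=(v(g^{-1}a))_{g\in\Gamma}\in\ell^1(\Gamma)$. This map is equivariant and $\|\nu\|=V$. For any numbers $|c_g|\le1$, the function $\sum_gc_g\,v\circ g^{-1}$ is harmonic over $B_{4R}(x)\setminus Z$ and is bounded by $\sup G$. By Proposition~\ref{grad}, it changes by at most $L\ell\sup G$ along a lift of a path of length $\ell$ in $B_R(x)\setminus Z$. Taking the supremum over $(c_g)$ gives the same bound for the change of $\nu$ in $\ell^1$. Proposition~\ref{crit} now applies. \qed

\section{Triviality of the Local Groups and Applications}\label{appl}

We first show that the finite groups are usually trivial. Then we derive a general position theorem and some topological restrictions.

\begin{defn}{\rm
A closed set $A$ is \emph{$R$-avoidable} at $x\in A$ if for some $r>0$ every loop in $B_r(x)\setminus A$ contracts in $B_R(x)\setminus A$. It is \emph{$1$-LCC} if it is $R$-avoidable at each of its points for every $R>0$.}
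\end{defn}

\begin{lem}\label{pigeon}
Let $Z$ be thin, and let $Z^1,Z^2,\dots$ be disjoint subsets which are open and closed in $Z$. Suppose $x_i\in Z^i$ and $x_i\to x$. Then for each $R>0$ the set $Z^i$ is $R$-avoidable at $x_i$ for all but finitely many $i$.
\end{lem}

\Pf Let $\Omega=B_{R/2}(x)$. By Theorem~\ref{thinthm} and Lemma~\ref{path} there is $r<R/2$ such that the loops in $B_r(x)\setminus Z$ fall into finitely many free homotopy classes of $\Omega\setminus Z$.

Suppose the conclusion fails for infinitely many $i$. For each large such $i$, choose a ball $B^i\subset B_r(x)$ about $x_i$ which misses $Z\setminus Z^i$. By (A) there is a loop $c_i$ in $B^i\setminus Z^i$ which contracts in $B^i$ but not in $B_R(x_i)\setminus Z^i$. Two of these loops, $c_i$ and $c_j$, are freely homotopic in $\Omega\setminus Z$. But $c_j$ contracts in $B^j\subset\Omega\setminus Z^i$. So $c_i$ contracts in $\Omega\setminus Z^i\subset B_R(x_i)\setminus Z^i$, a contradiction. \qed

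\Pfof{Theorem~\ref{count}}
Suppose that the points $y$ at which $\{y\}$ is not $R$-avoidable accumulate at $x$. Choose distinct such points $x_i\ne x$ with $d(x_i,x)\le2^{-i}$. The set $Z=\{x,x_1,x_2,\dots\}$ has dimension zero, so it is thin. This contradicts Lemma~\ref{pigeon}. For the last statement, let $R$ run through the numbers $1/n$. \qed

Next we obtain the \emph{disjoint arc--disc property} of geometric topology \cite{Da}.

\begin{theo}\label{arcdisc}
If $k\ge4$, then any continuous maps $\alpha:[0,1]\to X$ and $f:D^2\to X$ can be uniformly approximated by maps with disjoint images.
\end{theo}

\Pf Images of Lipschitz paths are thin, by Proposition~\ref{vol}. Among the Lipschitz paths within $\eps$ of $\alpha$, take a maximal family with pairwise disjoint images. It is uncountable. Otherwise Lemma~\ref{path} would let us build, one segment at a time, a piecewise geodesic within $\eps$ of $\alpha$ that misses all its members.

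We claim that some member has $1$-LCC image. If not, uncountably many members share a Lipschitz bound and a number $R$ such that the image is not $R$-avoidable at one of its points. The pairs formed by such a path and such a point lie in a separable metric space. So there is one pair $(\alpha_\infty,x)$ and a sequence of other, distinct pairs $(\alpha_i,x_i)$ within $2^{-i}$ of it. The union $Z$ of the images of $\alpha_\infty,\alpha_1,\alpha_2,\dots$ is compact and has dimension at most one. The image of each $\alpha_i$ is open and closed in $Z$. This contradicts Lemma~\ref{pigeon}.

Let $A$ be the image of a member given by the claim. By (A) and compactness, small loops in $X\setminus A$ near $f(D^2)$ contract in uniformly small subsets of $X\setminus A$. Triangulate $D^2$ finely and move the images of the vertices off $A$. Join them by short paths using Lemma~\ref{path}, and fill in the triangles. \qed

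In the next two corollaries the hypothesis forces $k\ge3$, because $X$ is a manifold of dimension at most two when $k\le2$ \cite{KL,BD}.

\begin{coro}\label{cone}
Suppose that an open subset of an $\RCD(K,N)$ space is homeomorphic to the open cone over a closed connected manifold $M$ of dimension at least two. Then $\pi_1(M)$ is finite.
\end{coro}

\Pf Let $U$ be the cone and $x$ its vertex. Every small punctured ball about $x$ contains a cross section, so its fundamental group maps onto $\pi_1(U\setminus\{x\})=\pi_1(M)$. Apply Theorem~\ref{main}. \qed

\begin{coro}\label{three}
Suppose that a punctured neighborhood of a point $x$ in an $\RCD(K,N)$ space is a $3$-manifold without boundary. Then $x$ has a neighborhood homeomorphic to the cone over $S^2$ or $\R P^2$.
\end{coro}

\Pf Write $B^*_r=B_r(x)\setminus\{x\}$, and see \cite{He} for the facts about $3$-manifolds. Given a small $s$, take $r$ from Theorem~\ref{main} for $B^*_s$. Let $\Sigma\subset B_r^*$ be a closed PL surface bounding a compact neighborhood of $x$. The group of each component of $\Sigma$ has finite image in $\pi_1(B^*_s)$. Compress $\Sigma$ in $B^*_s$ as long as the loop theorem allows. This preserves the finiteness and the mod $2$ homology class. The resulting components are $\pi_1$-injective, so they are spheres or two-sided projective planes. Together they still separate $x$ from $X\setminus B_s(x)$.

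Now let $\rho$ be so small that loops in $B_{3\rho}(x)$ contract in $X$. By Lemma~\ref{path} and compactness, for small $s$ all points at distance $\rho$ from $x$ can be joined to each other in $B_{3\rho}(x)\setminus B_s(x)$. Take the region containing $x$ cut off above, and add the components of its complement that lie in $B_\rho(x)$. The frontier of this neighborhood is connected. Otherwise some loop in $B_{3\rho}(x)$ would cross one component of the frontier exactly once, and could not contract.

So $x$ has a basis of nested compact neighborhoods $N_i$, each bounded by one sphere or projective plane. Let $W_i$ be the $3$-manifold between $\partial N_i$ and $\partial N_{i+1}$. Since $\chi(\partial W_i)$ is even, all the $\partial N_i$ are of the same type. They are $\pi_1$-injective, so $\pi_1(N_j\setminus\{x\})$ injects into $\pi_1(N_1\setminus\{x\})$. By Theorem~\ref{main} it is finite for large $j$.

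In the case of spheres this group is the free product of the $\pi_1(W_i)$, $i\ge j$. So $W_i$ is simply connected for large $i$, and it is $S^2\times I$ by the Poincar\'e conjecture. In the other case $W_i$ is nonorientable with finite fundamental group, which is then $\mathbb Z_2$. Its double cover is $S^2\times I$, and $W_i=\R P^2\times I$ by Livesay's theorem \cite{Li}. In both cases $N_j$ is a cone for large $j$. \qed

Finally, Myers' theorem persists after a small set is removed.

\begin{coro}
Let $X$ be an $\RCD(K,N)$ space with $K>0$ and essential dimension $k\ge3$. If $Z$ is closed and $\dim Z\le k-3$, then $\pi_1(X\setminus Z)$ is finite.
\end{coro}

\Pf Scale so that $K=N-1$. The cone $C(X)$ is an $\RCD(0,N+1)$ space \cite{Ke} of essential dimension $k+1$. The cone over $Z$, including the vertex, has dimension at most $k-2$. Its complement in any ball about the vertex is homotopy equivalent to $X\setminus Z$, compatibly with the inclusions. Apply Theorem~\ref{main}. \qed

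\section{Appendix}

Here we prove the two lemmas used in Proposition~\ref{vol}.

\medskip
\Pfof{Lemma~\ref{drift}}
Write $\psi_s(y)=p_s(y,y)$. At the points described in (B), rescaled heat kernels converge to the Euclidean one. So $\m(B_{\sqrt s}(y))\psi_s(y)\to\omega_k(4\pi)^{-k/2}$, which gives $L_s\to\log\theta$.

Fix $s$ and $y$. For $0<\tau\le s/2$ let $u=p_{s-\tau}(y,\cdot)$ and $v=p_\tau(y,\cdot)$, and put
\[
F(\tau)=\int\la\nabla g,\nabla u\ra\,v\,d\m .
\]
Then $F(s/2)=-\frac12\int\Delta g\;p_{s/2}(y,\cdot)^2\,d\m$.

We also claim that $F(0^+)=\frac12\la\nabla g,\nabla\psi_s\ra(y)$ for almost every $y$. By the semigroup property and (C), the function $q(t,z,y')=\la\nabla g,\nabla p_t(z,\cdot)\ra(y')$ can be chosen continuous in $(t,z)$, locally uniformly in $y'$. So $F(0^+)=q(s,y,y)$ at Lebesgue points of $y\mapsto q(s,y,y)$. Differentiating $\psi_s(y)=\int p_{s/2}(z,y)^2d\m(z)$ gives $\la\nabla g,\nabla\psi_s\ra(y)=2q(s,y,y)$, which proves the claim.

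The heat equation, integration by parts and the definition of the Hessian give
\begin{align*}
F'(\tau)&=\int\la\nabla g,\nabla u\ra\Delta v+\la\nabla g,\nabla v\ra\Delta u+v\,\Delta u\,\Delta g\;d\m\\
&=\int-2\Hess g(\nabla u,\nabla v)+\Delta g\,\big(\la\nabla u,\nabla v\ra+v\Delta u\big)\,d\m .
\end{align*}
Therefore, for almost every $y$,
\begin{equation}\label{comm}
\begin{split}
&\la\nabla g,\nabla\psi_s\ra(y)=-\int\Delta g\;p_{s/2}(y,\cdot)^2\,d\m\\
&\qquad+\int_0^{s/2}\!\!\int4\Hess g(\nabla u,\nabla v)-2\Delta g\,\big(\la\nabla u,\nabla v\ra+v\Delta u\big)\,d\m\,d\tau .
\end{split}
\end{equation}

Let $h=|\Hess g|+|\Delta g|$ and $h^*=\sup_tP_th$. By Stein's maximal theorem, $\|h^*\|_2\le C\|h\|_2$. By (C) we have
\[
\sqrt s\,|\nabla u|+s|\Delta u|\le C\psi_s(y),\qquad|\nabla v|\le C\tau^{-1/2}p_{2\tau}(y,\cdot).
\]
So the inner integral in (\ref{comm}) is at most $C(s\tau)^{-1/2}\psi_s(y)h^*(y)$ in absolute value. The first term is at most $C\psi_s(y)h^*(y)$. Hence $|\la\nabla L_s,\nabla g\ra|\le Ch^*$. It remains to prove convergence almost everywhere.

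By (B), up to a null set $X$ is covered by countably many Borel sets, on each of which the gradients of $k$ test functions $e_1,\dots,e_k$ form a basis. Let $y$ be a regular point of one of these sets with $h^*(y)<\infty$. Assume that $y$ is a Lebesgue point of $\Delta g$, $|\Hess g|^2$, $\la\nabla e_a,\nabla e_b\ra$ and $\Hess g(\nabla e_a,\nabla e_b)$. Almost every point is of this kind. After a linear change, the $\nabla e_a$ are orthonormal at $y$. Let $S$ be the matrix of $\Hess g$ at $y$ in this basis. Then the mean square of $\Hess g-\sum S_{ab}\,de_a\otimes de_b$ over $B_\rho(y)$ tends to zero with $\rho$.

Rescale $X$ at $y$ by $s^{-1/2}$ and normalize the measure. By (F), the rescaled $e_a$ subconverge strongly in $W^{1,2}_{\rm loc}$ to orthonormal linear functions on $\R^k$, and $u$ and $v$ converge to Euclidean heat kernels. The tails of the integrals are uniformly small by (C), and the integrand in $\tau$ is dominated as above. So the limit of (\ref{comm}) divided by $\psi_s(y)$ may be computed in $\R^k$, with $\Hess g$ and $\Delta g$ replaced by the constants $S$ and $\Delta g(y)$. In $\R^k$,
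\[
\int p_{s/2}^2=\psi_s,\qquad\int\la\nabla u,\nabla v\ra+v\Delta u=0,\qquad\int S(\nabla u,\nabla v)=\frac{\tr S}{2s}\,\psi_s .
\]
Thus $\la\nabla g,\nabla\log\psi_s\ra(y)\to\tr S-\Delta g(y)$, as required. \qed

\Pfof{Lemma~\ref{dens}}
Consider sequences $(X_i,x_i)$ of $\RCD(K,N)$ spaces of essential dimension $k$, with $\diam X_i\ge1$ and $\m_i(B_1(x_i))=1$. Call such a sequence \emph{bad} if for some $c_i\to0$ the sets $E_i=\{\theta_i<c_i\}\cap B_1(x_i)$ have measure bounded away from zero. By scaling, it suffices to show that there are no bad sequences.

Suppose there are, and choose a convergent one whose limit has the largest possible essential dimension $j$. By (F), $1\le j\le k$. The measures $\m_i|_{E_i}$ subconverge to a nonzero measure dominated by the limit measure. Choose a regular point of the limit which is a Lebesgue point of its density, with positive value. Blowing up at this point slowly enough, we get a bad sequence which converges to $\R^j$ and whose lower curvature bounds tend to zero. We keep the same notation for it.

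By (F) there are uniformly Lipschitz harmonic maps $u_i:B_4(x_i)\to\R^j$ converging to the identity, such that
\[
h_i=\sum_{a,b}|\la\nabla u_i^a,\nabla u_i^b\ra-\delta_{ab}|\to0\quad\text{in }L^1(B_3(x_i)).
\]
By the maximal inequality there are $\delta_i\to0$ and Borel sets $G_i\subset B_1(x_i)$ with $\m_i(G_i)\to1$, such that the mean of $h_i$ over $B_\rho(y)$ is at most $\delta_i$ for all $y\in G_i$ and $\rho\le1$. For $y\in G_i$ let
\[
r_y=\max\big\{d(y,z):z\in\overline{B_2(x_i)},\ |u_i(z)-u_i(y)|\le\tfrac12d(y,z)\big\}.
\]
Then $r_y\to0$ uniformly as $i\to\infty$.

On the set where $r_y=0$ the map $u_i$ is uniformly bi-Lipschitz. As $j\le k$, this set has bounded $\mathcal H^k$ measure. So it meets $E_i$ in $\m_i$-measure at most $Cc_i$.

Cover the rest of $G_i$ by balls $B^a=B_{10r_a}(y_a)$, where $r_a=r_{y_a}>0$ and the balls $B_{2r_a}(y_a)$ are disjoint. By doubling, $\sum_a\m_i(B^a)\le C$. For $a\ne b$ we have $d(y_a,y_b)\ge2(r_a+r_b)$, so $|u_i(y_a)-u_i(y_b)|>r_a+r_b$. Thus the Euclidean balls of radius $r_a$ about the points $u_i(y_a)$ are disjoint, and $\sum_ar_a^j\le C$. The balls with $\m_i(B^a)\le\sqrt{c_i}\,r_a^j$ therefore have total measure tending to zero. Hence for each large $i$ there is a ball $B^a$ with
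\[
\m_i(B^a)>\sqrt{c_i}\,r_a^j\qquad\text{and}\qquad\m_i(E_i\cap B^a)\ge c\,\m_i(B^a),
\]
where $c>0$ does not depend on $i$.

Rescale so that $B^a$ has radius one and measure one. On $E_i$ the new density is at most $c_i(10r_a)^k/\m_i(B^a)\le10^k\sqrt{c_i}$. So the new sequence is bad. Since $y_a\in G_i$ and $r_a\to0$, the rescaled maps $u_i-u_i(y_a)$ subconverge to a harmonic map with orthonormal gradients on an $\RCD(0,N)$ limit space. By (F) this space is $\R^j\times W$, and the map is the projection. By the definition of $r_a$, the projection shrinks some nonzero distance by at least half. So $W$ is not a point, and the limit has essential dimension greater than $j$. This contradicts the choice of $j$. \qed

\end{document}
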